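\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\title{Convexity of highest waves on water of finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two-dimensional irrotational steady gravity waves. We prove that the profile of every highest Stokes wave, on water of any depth, and of every highest solitary wave is strictly convex away from the crests. This is the second conjecture of Stokes, for which, as far as we know, a proof was available only on deep water. It follows that the inclination of a highest wave is less than $30$ degrees except at the crests. We also prove that smooth waves behave in the opposite way: as they approach stagnation, the number of inflection points per period, and the number of points where the inclination crosses $30$ degrees, tend to infinity. Both results come from one harmonic function, obtained by changing the wavelength while the Bernoulli level is kept fixed.
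\end{abstract}

\maketitle

\section{Introduction}

Two conjectures about the travelling wave of greatest height go back to Stokes \cite{Stokes}. The first says that each crest is a stagnation point at which the surface has a corner of $120^\circ$. The second says that the profile is convex between consecutive crests. The first is a local statement, while the second concerns the whole wave and cannot be decided by an analysis of the singularity alone.

Highest, or extreme, waves were constructed as limits of the smooth waves found by Keady and Norbury \cite{KN}. This was done by Toland \cite{Toland} and McLeod \cite{McLeod97} in the periodic case and by Amick and Toland \cite{AT} for solitary waves. More recently Kozlov and Lokharu \cite{KL} obtained highest waves on finite depth, also with vorticity, by fixing the Bernoulli constant and using the wavelength as the bifurcation parameter.

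The first conjecture was proved by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{Plotnikov82}; see also \cite{Varvaruca06,VW}. Amick and Fraenkel \cite{AF} derived an expansion of the inclination near the corner, and McLeod \cite{McLeod87} found the sign of its first correction, which agrees with convexity. Amick \cite{Amick} bounded the inclination along the whole profile by $31.15^\circ$.

Less is known about the second conjecture. The closest result to ours is due to Plotnikov and Toland \cite{PT}, who proved that on deep water there exists an extreme periodic wave with a convex profile. Kobayashi \cite{Kobayashi} gave a computer-assisted proof that the extreme Stokes wave on deep water is unique, so that this wave is the only one. We know of no proof of convexity for waves on finite depth or for the highest solitary wave. With vorticity the conjecture can fail, since the profile may be concave near the crest \cite{KL2}.

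One obstacle is that smooth waves do not seem to approach the convex shape in a monotone way. McLeod \cite{McLeod97} proved that their inclination exceeds $30^\circ$ when they are close to stagnation. The asymptotic theory of Longuet-Higgins and Fox \cite{LHF} and the computations in \cite{CG,DHS} indicate that it oscillates about $30^\circ$ more and more often. The computations resolve only a few oscillations, and we know of no proof that their number is unbounded; see the survey \cite{Survey}.

In this paper we settle both questions for irrotational waves. Theorem \ref{thm:convex} gives strict convexity of every extreme Stokes or solitary wave, and Theorem \ref{thm:osc} shows that the number of oscillations tends to infinity. We use a deformation that resembles the variation of the wavelength at a fixed Bernoulli constant in \cite{KL}. Stretching a wave about a point of the Bernoulli level changes its wavelength and leaves that level in place. The derivative of this deformation is a harmonic function $Z$ satisfying the linearized surface condition. As in the proof of the regularity theorem in \cite{KL}, we then study a quotient of two solutions, here $Z$ divided by the vertical velocity. On the surface this quotient is the abscissa at which the tangent line meets the Bernoulli level, and it is monotone exactly when the profile is convex.

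Several other ingredients have precedents. The function $Z$ appears in the monotonicity formula of Varvaruca and Weiss \cite{VW}. Nodal arguments are combined with a scaling derivative in the work of Frank and Lenzmann \cite{FL} on nonlocal ground states. The $L^2$ estimate in Proposition \ref{p:corner} is in the spirit of \cite{AFT,Varvaruca06}, and the limiting flow in Section \ref{s:osc} is the one used in \cite{LHF,McLeod97,Plotnikov91}.

\section{Statement of the problem}

We consider an ideal fluid without vorticity or surface tension, in a frame moving with the wave. The units are chosen so that the gravitational constant and, on finite depth, the mass flux are equal to one. The stream function $\psi$ and the surface profile $\eta$ solve
\begin{subequations}\label{sys}
\begin{alignat}{2}
\Delta\psi&=0 &\qquad&\text{in } D_\eta=\{0<y<\eta(x)\},\\
\tfrac12|\nabla\psi|^2+y&=r &&\text{on } y=\eta,\label{bern}\\
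\psi&=1&&\text{on } y=\eta,\\
\psi&=0&&\text{on } y=0.\label{bottom}
\end{alignat}
\end{subequations}
Here $r$ is the Bernoulli constant, and we call the line $y=r$ the Bernoulli level. On deep water $D_\eta=\{y<\eta(x)\}$, and \eqref{bottom} is replaced by $\nabla\psi\to(0,c)$ uniformly as $y\to-\infty$, for some $c>0$.

\subsection{Stokes and solitary waves}

We assume that $\eta$ is continuous and non-constant, that $\psi\in C^1(\overline{D_\eta})$, and that both are even in $x$. By a wave we mean a solution of one of the following two types.
\begin{itemize}
\item A \emph{Stokes wave}, on finite or infinite depth, is $2L$-periodic in $x$, and $\eta$ is non-increasing on $[0,L]$. Its crests lie at $x\in 2L\mathbb Z$.
\item A \emph{solitary wave} has finite depth and one crest at $x=0$, and we put $L=\infty$. The profile is non-increasing on $[0,\infty)$, and $\eta\to d$, $\nabla\psi\to(0,1/d)$ uniformly as $x\to\infty$, where $0<d<1$.
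\end{itemize}
The inequality $d<1$ says that the Froude number exceeds one, which is a known property of solitary waves \cite{AT,McLeod84}. Away from the crests we require that the solution be smooth up to the boundary and that $\psi_y>0$. A wave is \emph{regular} if this holds at the crests too. It is \emph{extreme} if $\eta(0)=r$ and
\begin{equation}\label{corner}
\eta'(x)\to-1/\sqrt3\quad\text{as } x\to0+.
\end{equation}
Property \eqref{corner} is the first Stokes conjecture \cite{AFT,Plotnikov82}. We include it, like the inequality $d<1$, in the definition in order to make clear what is used. By Lewy's theorem \cite{Lewy}, near any surface point where $\nabla\psi\ne0$ the profile is real-analytic and $\psi$ extends harmonically across it.

\subsection{Hodograph transform}

Let $D=D_\eta\cap\{0<x<L\}$ and let $O=(0,\eta(0))$ be the crest. The rest of $\partial D$ consists of the surface $S=\{y=\eta(x),\ 0<x<L\}$ and the set
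\[
\Gamma=C\cup B\cup T.
\]
Here $C$ is the vertical side below the crest, $B$ is the bottom, and $T$ is the side $x=L$. These sides contain their endpoints other than $O$. For solitary waves $T$ is empty, and on deep water $B$ is empty.

Put $p=1-\psi$ and define the potential $\phi$ by $\nabla\phi=(\psi_y,-\psi_x)$ and $\phi=0$ on $C$. Then $w=p+i\phi$ is a holomorphic function of $z=(r-y)+ix$, and
\[
W:=\frac{dw}{dz}=\psi_y+i\psi_x=qe^{i\theta},\qquad |\theta|<\tfrac\pi2 .
\]
Thus $q$ is the speed, and $\tan\theta=-\eta'$ on $S$. Since $\psi$ increases along vertical lines and $\phi$ increases along streamlines, $w$ maps $\overline D$ homeomorphically onto the closure of
\[
\Pi=\{0<p<h,\ 0<\phi<\ell\}.
\]
Here $h=1$ on finite depth, $h=\infty$ on deep water, and $\ell=\infty$ for solitary waves. We use the same letters for corresponding sets and functions in the two planes. In particular $O$ is the origin, $C$ lies on $\phi=0$ and $S$ lies on $p=0$. On $S$ we have $q^2=2(r-y)$ and $dz=(\sin\theta+i\cos\theta)\,q^{-1}d\phi$. Together with the Cauchy--Riemann equations for $\log W$ this gives
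\begin{equation}\label{levi}
(q^3)_\phi=3\sin\theta,\qquad -\theta_p=q^{-3}\sin\theta\qquad\text{on } S.
\end{equation}

We also write $w=e^{\xi+i\alpha}$, so that $\alpha=0$ on $C$ and $\alpha=\pi/2$ on $S$. The Stokes corner flow has $\theta=\alpha/3$, and the deviation from it is measured by
\[
\beta=\theta-\frac{\alpha}{3}\quad\text{in }\Pi,\qquad A=\frac{2q^3}{3\phi}\quad\text{on } S.
\]
The function $\beta$ is bounded, harmonic and zero on $C$, and $\beta_\alpha=(\log q)_\xi-\frac13$. By \eqref{levi},
\begin{equation}\label{ode}
\beta=\theta-\frac\pi6,\qquad A_\xi+A=2\sin\theta,\qquad \beta_\alpha=\frac{A_\xi}{3A}\qquad\text{on } S.
\end{equation}
For an extreme wave $A=2\phi^{-1}\int_0^\phi\sin\theta$. Hence \eqref{corner} implies that $A\to1$ at $O$. It also implies that $\beta\to0$ at $O$, because $\beta$ is bounded and its boundary values tend to zero there.

\subsection{Statements of main results}

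\begin{theorem}[Convexity]\label{thm:convex}
Let $(\psi,\eta)$ be an extreme Stokes wave on water of finite or infinite depth, or an extreme solitary wave. Then $\eta''>0$ everywhere except at the crests.
\end{theorem}

\begin{corollary}[Sharp bound for the inclination]\label{cor:slope}
Every extreme wave satisfies $|\psi_x|<\psi_y/\sqrt3$ in $\overline{D_\eta}$, except at the crests. In particular, on the surface and away from the crests,
\[
|\eta'|<1/\sqrt3,\qquad \tfrac32(r-y)<\psi_y^2\le2(r-y).
\]
\end{corollary}

The constants $1/\sqrt3$ and $\frac32$ cannot be improved, in view of \eqref{corner}.

\begin{theorem}[Oscillations of almost highest waves]\label{thm:osc}
Let $(\psi^{(j)},\eta_j)$ be regular Stokes or solitary waves with Bernoulli constants $r_j$ and half-periods $L_j\in(0,\infty]$. Assume that
\[
r_j-\eta_j(0)\to0,\qquad \inf_jL_j>0 .
\]
Then the number of sign changes on $(0,L_j)$ of each of the functions $|\eta_j'|-1/\sqrt3$ and $\eta_j''$ tends to infinity.
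\end{theorem}

On finite depth the condition on $L_j$ holds automatically when the Bernoulli constant is fixed, by the lower bound for the wavelength in \cite[Theorem 3.4]{KL}. Both theorems therefore apply to the bifurcation curves of \cite{KL}. For $r>2^{2/3}$ such a curve contains a sequence of Stokes waves converging to an extreme Stokes wave \cite[Corollary 2.3]{KL}. The members of this sequence have arbitrarily many inflection points, while the limit has none.

\section{Preliminaries}

\subsection{The dilation function}

The functions $1+\lambda^{-3/2}\big(\psi(\lambda x,r+\lambda(y-r))-1\big)$, $\lambda>0$, satisfy the surface conditions in \eqref{sys} with the same $r$ and have half-period $L/\lambda$. Their derivative at $\lambda=1$ is
\begin{equation}\label{Z}
Z=x\psi_x+(y-r)\psi_y+\tfrac32(1-\psi)=\operatorname{Re}\big(\tfrac32w-zW\big).
\end{equation}
We compare $Z$ with the vertical velocity $v=\psi_x=q\sin\theta$. Both functions are harmonic. Moreover, $Z$ is even in $x$, and $v=0$ on $\Gamma$.

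\begin{lemma}\label{l:robin}
On the surface, away from stagnation points, there is a smooth function $a$ such that both $f=v$ and $f=Z$ satisfy
\begin{equation}\label{robin}
\partial_\nu f=af,
\end{equation}
where $\nu$ is the outer normal. We have $v>0$ in $D\cup S$. In the variables $(\xi,\alpha)$ condition \eqref{robin} reads
\begin{equation}\label{b}
f_\alpha=bf,\qquad b=\frac{2\cos\theta}{3A}-\theta_\xi\qquad\text{on } S.
\end{equation}
Furthermore,
\begin{equation}\label{link}
\frac{Z}{q}=\frac{3p}{2q}-(r-y),\qquad \frac{d}{dp}\Big(\frac Zq\Big)=-\frac{3}{2q}\,\beta_\alpha\qquad\text{on } C.
\end{equation}
\end{lemma}

\begin{proof}
The function $\mathcal P=\frac12|\nabla\psi|^2+y-r$ vanishes on the surface, so $\nabla\mathcal P=\mu\nabla\psi$ there for a smooth $\mu$. Differentiation gives
\[
\nabla\psi\cdot\nabla v=\mathcal P_x,\qquad \nabla\psi\cdot\nabla Z=x\mathcal P_x+(y-r)\mathcal P_y-\mathcal P .
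\]
On the surface the right-hand sides equal $\mu v$ and $\mu Z$. This is \eqref{robin} with $a=\mu/q$.

On $S$ we have $v=-\eta'\psi_y\ge0$, and $v\to0$ at infinity if $D$ is unbounded. Since $\eta$ is not constant, $v>0$ in $D$ by the maximum principle. A zero of $v$ on $S$ would contradict \eqref{robin} and the Hopf lemma.

Next, $b=v_\alpha/v=(\log q)_\alpha+\theta_\alpha\cot\theta$. Here $(\log q)_\alpha=-\theta_\xi$ and $\theta_\alpha=(\log q)_\xi=2\sin\theta/(3A)$, which gives \eqref{b}. Finally, on $C$ we have $Z=\frac32p-(r-y)q$ and $d(r-y)/dp=1/q$. Therefore $(Z/q)_p=\frac1{2q}-\frac3{2q}(\log q)_\xi$, and \eqref{link} follows.
\end{proof}

\subsection{Signs at the bottom, below the trough and at infinity}

We orient $B\cup T$ by going along $B$ in the direction of increasing $x$ and then upwards along $T$.

\begin{lemma}\label{l:signs}
Every wave has the following properties.
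\begin{itemize}
\item[(i)] $Z$ is strictly decreasing along $B\cup T$ and is negative at some point of $\Gamma$.
\item[(ii)] Let $s\in\R$. For a solitary wave $Z-sv<0$ for all large $x$. On deep water $Z-sv>0$ at all large depths.
\item[(iii)] $\beta\le0$ on $\Gamma$, and the set $\{\beta>0\}$ is bounded.
\end{itemize}
\end{lemma}

\begin{proof}
By the Hopf lemma, $v_y>0$ on $B$ and $v_x<0$ on $T$, apart from the endpoints. Hence
\[
Z_x=-rv_y<0\ \text{ on } B,\qquad Z_y=(r-y)v_x-\tfrac12\psi_y<0\ \text{ on } T.
\]
At a trough $Z=-(r-y)\psi_y<0$. For solitary waves the last claim in (i) follows from (ii).

On deep water a Fourier expansion shows that $\nabla\psi-(0,c)$ decays exponentially. So $Z=-\frac12cy+O(1)$, which gives (ii) in this case.

For a solitary wave we first check that $\theta$ decays exponentially. Since $q^{-3}\to d^3<1$, there are small $\delta,k>0$ and a large $\phi_0$ such that
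\[
q^{-3}<k\cot\big(k(1+\delta)\big)<(1+\delta)^{-1}\quad\text{on } S\cap\{\phi\ge\phi_0\}.
\]
Let $g=\theta-Ke^{-k\phi}\sin\big(k(1+\delta-p)\big)$, with $K$ so large that $g\le0$ for $\phi=\phi_0$. Then $g\le0$ on $B$, and $g\to0$ at infinity. By \eqref{levi} we have $-g_p\le q^{-3}g$ on $S\cap\{\phi\ge\phi_0\}$. A positive maximum of $g/(1+\delta-p)$ over $\phi\ge\phi_0$ would be attained on $S$, and there $-g_p\ge g/(1+\delta)$, which is impossible. Thus $g\le0$, and so $x\psi_x\to0$. Since $r=d+\frac12d^{-2}$, we obtain
\[
Z-sv=\frac32-\frac rd-\frac y{2d}+o(1)\le\frac12\big(1-d^{-3}\big)+o(1)\quad\text{as } x\to\infty,
\]
and (ii) follows.

On $\Gamma$ we have $\theta=0$, so $\beta\le0$. For a solitary wave $\beta\to-\pi/6$ at infinity. On deep water the sine series of $\theta$ gives $\theta\le K\phi e^{-\pi p/\ell}$ for large $p$, whereas $\alpha\ge\phi/(2p)$. This proves (iii).
\end{proof}

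\subsection{Nodal domains}

A \emph{nodal domain} of a function $f$ is a connected component of the set $\{f\ne0\}$ in $\overline D\setminus\{O\}$. Note that it may contain boundary points. A \emph{cross-cut} is a simple arc that joins a point of $C$ to a point of $S$ and otherwise lies in $D$. A nodal domain that meets both $C$ and $S$ contains a cross-cut.

By the Jordan curve theorem a cross-cut splits $D$ into two parts. The part adjacent to $O$ is bounded, and we call its closure the \emph{inner part}. A nodal domain that avoids the cross-cut and meets the inner part is contained in the inner part.

\begin{lemma}\label{l:picone}
Let $s\in\R$ and let $G$ be a nodal domain of $f=Z-sv$ that does not meet $\Gamma$. Then
\begin{equation}\label{growth}
\liminf_{R\to\infty}\,R^{-2}\iint_{G\cap\{|w|<R\}}f^2\,dp\,d\phi>0 .
\end{equation}
Consequently, for a wave every nodal domain of $Z-sv$ meets $\Gamma$.
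\end{lemma}

\begin{proof}
The function $\chi=|f|\mathbf 1_G$ is locally Lipschitz in $\overline D\setminus\{O\}$ and vanishes on $\Gamma$. It tends to zero at $O$. Indeed, at a stagnation point $f(O)=0$. At a regular crest $f(O)<0$, so $G$, which misses $C$, stays away from $O$.

Let $\kappa$ be a Lipschitz function with compact support in $\overline D\setminus\{O\}$, and put $g=\kappa\chi$. Testing $\Delta f=0$ with $\kappa^2f\mathbf 1_G$ and using \eqref{robin}, we get
\[
\iint|\nabla g|^2-\int_Sag^2=\iint\chi^2|\nabla\kappa|^2 .
\]
Testing $\Delta v=0$ with $g^2/(v+\epsilon)$, where $\epsilon>0$, gives Picone's identity
\[
\iint\Big|\nabla g-\frac{g}{v+\epsilon}\nabla v\Big|^2=\iint|\nabla g|^2-\int_Sa\,\frac{v}{v+\epsilon}\,g^2 .
\]
Letting $\epsilon\to0$, we obtain
\[
\iint v^2\big|\nabla(\kappa\chi/v)\big|^2\le\iint\chi^2|\nabla\kappa|^2 .
\]
This inequality is conformally invariant, and we use it in the $w$-plane. Take $\kappa=1$ for $2\rho\le|w|\le R/2$, $\kappa=0$ for $|w|\le\rho$ and for $|w|\ge R$, and $\kappa$ linear in $|w|$ in between. The contribution of $\rho<|w|<2\rho$ to the right-hand side tends to zero with $\rho$. If \eqref{growth} fails, then the contribution of $R/2<|w|<R$ tends to zero along a sequence $R\to\infty$. In that case $\chi/v$ is a positive constant in $D$. Then $Z$ is a multiple of $v$ and vanishes on $\Gamma$, contrary to Lemma \ref{l:signs}(i).

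In particular $G$ is unbounded. But by Lemma \ref{l:signs}(ii) an unbounded nodal domain meets $\Gamma$, which proves the last claim.
\end{proof}

The next lemma applies to extreme waves with the lower sign. The upper sign will be needed in Section \ref{s:osc}.

\begin{lemma}\label{l:unstable}
Assume that $\Pi$ contains a half-strip $\{\pm\xi>\xi_0,\ 0<\alpha<\pi/2\}$, and that $\theta\to\pi/6$ and $A\to1$ on $S$ as $\xi\to\pm\infty$. Then $Z$ takes both signs in $\{\pm\xi>\xi_1\}$ for every $\xi_1>\xi_0$.
\end{lemma}

\begin{proof}
Suppose that $Z$ does not change sign there. Since $Z$ is even, not identically zero and satisfies \eqref{b}, the maximum principle and the Hopf lemma show that it has no zeros in $\{\pm\xi>\xi_1,\ 0\le\alpha\le\pi/2\}$. Let $\kappa(\xi)$ be smooth with compact support in $\{\pm\xi>\xi_1\}$. Testing $\Delta Z=0$ with $\kappa^2/Z$ gives
\[
\frac\pi2\int(\kappa')^2\,d\xi\ \ge\ \int b\kappa^2\,d\xi=\int\Big(\frac{2\cos\theta}{3A}\,\kappa^2+\Big(\theta-\frac\pi6\Big)(\kappa^2)'\Big)d\xi .
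\]
Translating $\kappa$ to $\pm\infty$, we find that $\frac\pi2\int(\kappa')^2\ge\frac1{\sqrt3}\int\kappa^2$ for all $\kappa\in C_c^\infty(\R)$. This is false for slowly varying $\kappa$.
\end{proof}

\subsection{An estimate near the crest}

Suppose that $\beta_\alpha(c)\ne0$ at an interior point $c$ of $C$. Then a short arc issuing from $c$ lies, apart from $c$, in a nodal domain of $\beta$ whose sign is that of $\beta_\alpha(c)$. We say that this nodal domain is \emph{adjacent} to $c$. If it meets $S$, then together with $c$ it contains a cross-cut.

\begin{proposition}\label{p:corner}
For an extreme wave, $\beta_\alpha$ does not change sign on $C$ in some neighbourhood of $O$.
\end{proposition}

\begin{proof}
Let $\epsilon=1/10$. For $\xi_1\in\R$ put $S_1=S\cap\{\xi<\xi_1\}$ and $\|g\|^2=\int_{S_1}e^{2\epsilon\xi}g^2\,d\xi$. The function $N=A-1$ is bounded on $S_1$. By \eqref{ode} and integration by parts,
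\[
\|2\sin\theta-1\|^2=\|N_\xi+N\|^2=\|N_\xi\|^2+(1-2\epsilon)\|N\|^2+e^{2\epsilon\xi_1}N(\xi_1)^2\ge\|A_\xi\|^2 .
\]
As $\xi\to-\infty$ we have $|2\sin\theta-1|\le(\sqrt3+o(1))|\beta|$ and $A\to1$. Since $\beta_\alpha=A_\xi/(3A)$ and $1/\sqrt3<3/5$, there is $\xi_0$ such that
\begin{equation}\label{upper}
\|\beta_\alpha\|\le\tfrac35\|\beta\|\quad\text{whenever }\xi_1\le\xi_0 .
\end{equation}

Assume that the proposition is false. Then there are points $c_1,c_2,\dots$ of $C$, moving monotonically to $O$, at which $\beta_\alpha$ has alternating signs, starting with a positive one. Let $G_k$ be the nodal domain of $\beta$ adjacent to $c_k$.

By Lemma \ref{l:signs}(iii), $G_1$ is bounded and misses $\Gamma$. Since $\beta\to0$ at $O$, the maximum principle shows that $G_1$ meets $S$. This gives a cross-cut $\gamma_1$ from $c_1$. The domain $G_2$ lies in the inner part of $\gamma_1$, so it is also bounded and misses $\Gamma$. Hence it meets $S$ and gives a cross-cut $\gamma_2$. Continuing in this way, we obtain cross-cuts $\gamma_k$ whose endpoints on $S$ move monotonically towards $O$, and $\beta$ has alternating signs at these endpoints. As $\beta$ is analytic on $S$, the endpoints converge to $O$.

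Fix $k$ such that $\gamma_k$ ends at a point with $\xi<\xi_0$. Let $G=G_{k+1}$, and let $\xi_1\le\xi_0$ be the supremum of $\xi$ over $G\cap S$. Denote by $E$ the union of all nodal domains of $\beta$ that meet $S_1$. Consider such a domain $G'\ne G$ and a point of $G'\cap S_1$. There is a cross-cut from $c_{k+1}$ through $G$ that ends on $S_1$ beyond this point, and $G'$ lies in its inner part. It follows that $E$ lies in the inner part of $\gamma_k$ and does not meet $S\setminus S_1$.

Thus $\chi=\beta\mathbf 1_E$, extended by zero, is bounded and locally Lipschitz in the strip $0\le\alpha\le\pi/2$. It vanishes for large $\xi$ and for $\alpha=0$. On the side $\alpha=\pi/2$ it equals $\beta$ for $\xi<\xi_1$ and zero otherwise.

Let $\kappa=e^{\epsilon\xi}\kappa_0(\xi+j)$, where $\kappa_0$ is smooth, $\kappa_0=0$ on $(-\infty,0]$ and $\kappa_0=1$ on $[1,\infty)$. Testing $\Delta\beta=0$ with $\kappa^2\chi$ in the variables $(\xi,\alpha)$, we get
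\[
\iint|\nabla(\kappa\chi)|^2=\iint(\kappa')^2\chi^2+\int_{S_1}\kappa^2\beta\beta_\alpha\,d\xi .
\]
Both $\beta$ and $\beta_\alpha$ are bounded on $S_1$. Letting $j\to\infty$, we obtain
\[
\iint e^{2\epsilon\xi}\chi_\alpha^2\le\epsilon^2\iint e^{2\epsilon\xi}\chi^2+\|\beta\|\,\|\beta_\alpha\| .
\]
Since $\chi(\xi,0)=0$, we have
\[
\int_0^{\pi/2}\chi^2\,d\alpha\le\int_0^{\pi/2}\chi_\alpha^2\,d\alpha,\qquad \chi(\xi,\tfrac\pi2)^2\le\frac\pi2\int_0^{\pi/2}\chi_\alpha^2\,d\alpha .
\]
Together with \eqref{upper} this yields
\[
(1-\epsilon^2)\frac2\pi\|\beta\|^2\le\frac35\|\beta\|^2 .
\]
But $(1-\epsilon^2)\frac2\pi>0.63$. So $\beta=0$ on $S_1$, which is impossible because $G$ meets $S_1$.
\end{proof}

\section{Proof of Theorem \ref{thm:convex} and Corollary \ref{cor:slope}}

Let $(\psi,\eta)$ be an extreme wave. We determine the sign of $Z$ first on $S$ and then on $C$. After that we show that $\eta''$ cannot vanish.

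\subsection{The sign of $Z$ on the surface}

We claim that
\begin{equation}\label{ZS}
Z\le0\quad\text{on } S.
\end{equation}
Suppose that $Z>0$ at a point of $S$. By Lemma \ref{l:picone} the nodal domain of this point meets $\Gamma$. If it meets $B\cup T$, then by Lemma \ref{l:signs}(i) it contains the whole preceding part of $B\cup T$. Hence it meets $C$; on deep water we also use Lemma \ref{l:signs}(ii) here. In any case there is a cross-cut $\gamma_1$ on which $Z>0$.

Let $\gamma_k$ be a cross-cut on which $Z$ has no zeros. By Lemma \ref{l:unstable}, $Z$ takes the opposite sign at some point of its inner part. The nodal domain $G$ of this point lies in the inner part, so it meets $C$ by Lemma \ref{l:picone}. It also meets $S$. Indeed, $Z(O)=0$, so otherwise the maximum of $|Z|$ over $\overline G$ would be attained in $D\cup C$ above the bottom. This contradicts the maximum principle, since $Z$ is even and harmonic across $C$. Thus $G$ contains a cross-cut $\gamma_{k+1}$.

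The endpoints of the arcs $\gamma_k$ on $C$ move monotonically towards $O$, and $Z$ has alternating signs at them. Since $Z$ is analytic on $C$, they converge to $O$. Hence $Z/q$ is not monotone on $C$ in any neighbourhood of $O$. By \eqref{link} this contradicts Proposition \ref{p:corner}, and \eqref{ZS} is proved.

\subsection{The sign of $Z$ below the crest}

On $S$ we have
\[
Z=-\psi_y\,(x\eta'+r-\eta)=x^2\psi_y\,\frac{d}{dx}\Big(\frac{r-\eta}{x}\Big).
\]
So \eqref{ZS} and \eqref{corner} give
\[
-\eta'\le\frac{r-\eta}{x}\le\frac1{\sqrt3}.
\]
This means that $\beta\le0$ on $S$. By Lemma \ref{l:signs}(iii) and the maximum principle,
\begin{equation}\label{betaneg}
\beta<0\quad\text{in } D.
\end{equation}
The Hopf lemma gives $\beta_\alpha<0$ at interior points of $C$. By \eqref{link}, $Z/q$ strictly increases with depth along $C$, and its limit at $O$ is non-negative. Hence $Z>0$ on $C$.

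Together with Lemma \ref{l:signs}(i), this shows that $Z$ changes sign exactly once along $\Gamma$. Recall that $Z-sv=Z$ on $\Gamma$. From Lemma \ref{l:picone}, and Lemma \ref{l:signs}(ii) in the case of deep water, we conclude:
\begin{equation}\label{two}
\text{for every $s\in\R$, the function $Z-sv$ has exactly one nodal domain of each sign.}
\end{equation}

\subsection{Strict convexity}

We need a local observation. Let $f\not\equiv0$ be harmonic near a surface point $P$ that is not a crest, let $f$ satisfy \eqref{robin}, and assume that $f(P)=0$ and $\nabla f(P)=0$. The first non-zero term in the Taylor series of $f$ is a homogeneous harmonic polynomial of degree $k\ge2$. By \eqref{robin}, $\partial_\nu f=O(\rho^k)$ along the surface, where $\rho$ is the distance to $P$. So the normal derivative of this polynomial vanishes on the tangent line. Therefore
\begin{equation}\label{local}
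f=c_0\rho^k\cos k\vartheta+O(\rho^{k+1}),\qquad c_0\ne0,\quad k\ge2,
\end{equation}
where $\vartheta$ is the angle measured from the tangent, and the directions $0<\vartheta<\pi$ point into the fluid.

Consider on $S$ the quotient
\[
X(x)=\frac Zv=x+\frac{r-\eta}{\eta'},\qquad X'(x)=-\frac{(r-\eta)\,\eta''}{(\eta')^2}.
\]
Suppose that $\eta''(x_0)=0$ for some $x_0\in(0,L)$. Put $P=(x_0,\eta(x_0))$ and $f=Z-X(x_0)v$. Then $f$ and its tangential derivative vanish at $P$, and so does $\partial_\nu f$ by \eqref{robin}. Thus \eqref{local} holds. Replacing $f$ by $-f$ if necessary, we may assume that $c_0>0$. Near $P$ we then have $f>0$ on the rays $\vartheta=\pi/(4k)$ and $\vartheta=7\pi/(4k)$, and $f<0$ on the ray $\vartheta=\pi/k$ between them.

By \eqref{two}, the first two rays can be joined by an arc in $D$ on which $f>0$. This produces a Jordan curve in $D\cup\{P\}$ on which $f\ge0$. Its interior lies in $D$ and contains an initial segment of the middle ray, where $f<0$. This contradicts the maximum principle.

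Hence $\eta''$ has no zeros on $(0,L)$. Since $\eta'$ tends to $-1/\sqrt3$ as $x\to0$ and to $0$ as $x\to L$, we have $\eta''>0$ there.

It remains to consider the trough $P$ of a Stokes wave, where $v=v_y=0$ and $\eta''=-v_x/\psi_y$. If $\eta''(L)=0$, then \eqref{local} holds for $f=v$. But $\cos k\vartheta$ changes sign on both $(0,\pi/2)$ and $(\pi/2,\pi)$, while $v>0$ in $D$. So $\eta''(L)>0$, and Theorem \ref{thm:convex} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor:slope}]
By symmetry it is enough to consider $\overline D\setminus\{O\}$. On $S$ we have $0<\theta<\pi/6$ by Theorem \ref{thm:convex} and \eqref{corner}. In $D$ the same inequalities follow from Lemma \ref{l:robin} and \eqref{betaneg}, and $\theta=0$ on $\Gamma$. Finally, $\psi_y^2=2(r-y)\cos^2\theta$ on the surface.
\end{proof}

\section{Proof of Theorem \ref{thm:osc}}\label{s:osc}

It is enough to show that every sequence as in the theorem has a subsequence along which the conclusion holds. We use the following uniqueness theorem. It was proved in \cite{AFT} with $\pi/3$ in place of $\pi/2$ and extended to the form below in \cite{Varvaruca06}.

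\begin{theorem}[\cite{AFT,Varvaruca06}]\label{thm:aft}
Let $\Theta$ be continuous on $(0,\infty)$, with $\inf\Theta>0$ and $\sup\Theta\le\pi/2$. If
\[
\Theta(\phi)=\frac1{3\pi}\int_0^\infty\log\Big|\frac{\phi+t}{\phi-t}\Big|\,\frac{\sin\Theta(t)}{\int_0^t\sin\Theta}\,dt\quad\text{for all }\phi>0,
\]
then $\Theta\equiv\pi/6$.
\end{theorem}

\subsection{The limiting flow}

Let $q_j\to0$ be the speeds at the crests. On $S$ we have $dx\le d\phi/q_j$, so $\ell_j\ge q_jL_j$. Hence both $\ell_j/q_j^3$ and $h_j/q_j^3$ tend to infinity. We divide $w$, $z$ and $W$ by $q_j^3$, $q_j^2$ and $q_j$ respectively. This preserves \eqref{levi}--\eqref{ode} and \eqref{b}--\eqref{link}, and the new rectangles exhaust the quadrant $\Pi=\{p>0,\ \phi>0\}$. The harmonic functions $\theta_j$ satisfy $0\le\theta_j<\pi/2$, vanish on $C$, and
\begin{equation}\label{inner}
-\partial_p\theta_j=\frac{\sin\theta_j}{I_j},\qquad I_j=q^3=1+3\int_0^\phi\sin\theta_j\qquad\text{on } S.
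\end{equation}

We reflect $\theta_j$ oddly across $C$ and apply the H\"older and Schauder estimates for the Neumann problem. A subsequence converges with all derivatives, locally in $\overline\Pi$, to a solution $\theta$ of \eqref{inner}; we write $I$ for the corresponding denominator. Since $W_j(0)=1$ and $z_j(0)=\frac12$, the functions $W_j$, $z_j$, $Z_j$ and $v_j$ converge as well. Their limits satisfy the same identities, and $Z(O)=-\frac12$. From now on $D=\Pi$ and $\Gamma=C$.

\begin{lemma}\label{l:inner}
For the limiting flow $v>0$ in $\Pi\cup S$. Moreover, $\theta\to\pi/6$ and $A\to1$ on $S$ as $\phi\to\infty$, and $Z=o(|w|)$ as $|w|\to\infty$.
\end{lemma}

\begin{proof}
Let $\kappa$ be smooth with compact support in $\Pi\cup S$. Testing $\Delta\theta_j=0$ with $\kappa^2/\theta_j$ gives
\[
\int_S\frac{\sin\theta_j}{\theta_jI_j}\,\kappa^2\,d\phi\le\iint|\nabla\kappa|^2 .
\]
If $\theta\equiv0$, then in the limit $\int_S\kappa^2\le\iint|\nabla\kappa|^2$ for all such $\kappa$. This fails for $\kappa(w/R)$ with large $R$. Hence $\theta>0$ in $\Pi$, and also on $S$ by the Hopf lemma. So $v>0$ there.

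Next, with $\theta(\phi)$ denoting the values on $S$,
\begin{equation}\label{nek}
\theta(\phi)=\frac1\pi\int_0^\infty\log\Big|\frac{\phi+t}{\phi-t}\Big|\,\frac{\sin\theta(t)}{I(t)}\,dt .
\end{equation}
To see this, truncate the non-negative Neumann data in \eqref{inner} and form their potentials with the kernel $\pi^{-1}\log(|w+it|/|w-it|)$. By the maximum principle these potentials do not exceed $\theta$. The difference between $\theta$ and their monotone limit extends by reflections to a bounded odd harmonic function in the plane, so it is zero.

Let $m>0$ be the minimum of $\theta$ over $[R,2R]\subset S$. The logarithm in \eqref{nek} is at least $\log3$ for $\phi,t\in[R,2R]$. Thus $m\ge 2c_1Rm/I(2R)$ with an absolute constant $c_1>0$, and so
\[
c_1\phi\le I(\phi)\le1+3\phi .
\]
We can therefore fix $K>1$ such that $I(K\phi)\ge2I(\phi)$ for $\phi\ge1$. Since $\sin\theta/I=\frac13(\log I)'$, restricting the integral in \eqref{nek} to $[\phi,K\phi]$ gives
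\[
\theta(\phi)\ge\frac{\log2}{3\pi}\,\log\frac{K+1}{K-1}\quad\text{for }\phi\ge1 .
\]

Let $R_k\to\infty$. The harmonic functions $\theta(R_kw)$ are bounded, and their Neumann data do not exceed $1/(c_1\phi)$. So a subsequence converges locally uniformly on $S$. By \eqref{nek} and dominated convergence the limit satisfies the assumptions of Theorem \ref{thm:aft}. Hence $\theta\to\pi/6$ on $S$, and then $A=2I/(3\phi)\to1$.

It follows that $\beta\to0$ uniformly as $\xi\to\infty$, and that $\beta_\alpha\to0$ on $S$ by \eqref{ode}. The $W^{1,4}$ estimate for the Neumann problem, applied after odd reflection across $C$, shows that $\nabla\beta\to0$ in $L^4$ on the rectangles $[\xi,\xi+1]\times[0,\pi/2]$. So the oscillation of the conjugate function $\log q-\xi/3$ on these rectangles tends to zero. On $S$ this function equals $\frac13\log(3A/2)$. Therefore
\[
W=(3w/2)^{1/3}(1+o(1)),\qquad z=\tfrac12+\int_0^w\frac{dw}{W}=(3w/2)^{2/3}(1+o(1)),
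\]
and \eqref{Z} gives $Z=o(|w|)$.
\end{proof}

The proofs of \eqref{growth} and of Lemma \ref{l:unstable} use only Lemma \ref{l:robin} and the fact that $Z$ does not vanish identically on $\Gamma$. So both apply to the limiting flow.

\subsection{Oscillations}

We extend $Z$ evenly to the half-plane $p>0$ and use the Phragm\'en--Lindel\"of principle: a subharmonic function that is non-positive on the boundary and bounded above by $o(|w|)$ is non-positive. The Poisson integral in this half-plane is denoted by $\mathcal H$.

\begin{lemma}\label{l:both}
For the limiting flow every nodal domain of $Z$ meets both $S$ and $C$.
\end{lemma}

\begin{proof}
Let $G$ be a nodal domain. The even extension $\chi$ of $|Z|\mathbf 1_G$ is subharmonic and $o(|w|)$. So $G$ meets $S$.

Suppose that $G$ misses $C$. We claim that then
\begin{equation}\label{div}
\int_{G\cap S}|Z|\,d\phi=\infty .
\end{equation}
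Otherwise $\chi\le\mathcal H[\chi(0,\cdot)]$, so the integrals $\int_\R\chi(p,\phi)\,d\phi$ are bounded uniformly in $p$. Then $\iint_{|w|<R}\chi^2=o(R)\cdot O(R)$, contrary to \eqref{growth}. In particular, $G\cap S$ is unbounded.

Let an unbounded nodal domain contain a point $P\in S$. Then no other nodal domain can meet both the part of $S$ beyond $P$ and the union of $C$ with the part of $S$ before $P$. Indeed, an arc joining these two sets would enclose the first domain in a bounded region.

Fix $P\in G\cap S$, and suppose that a nodal domain $G'\ne G$ contains a point $P'\in S$ beyond $P$. By the remark just made, $G'$ misses $C$, so it is unbounded by \eqref{growth}. But $G$ meets $S$ both before and beyond $P'$, which contradicts the same remark.

Thus $Z$ does not change sign on $S$ beyond $P$, and we may assume that $Z\ge0$ there. By \eqref{div} we can cut off $Z(0,\cdot)$ to obtain a continuous, compactly supported function $g\le Z(0,\cdot)$ with $\int_\R g>0$. Then
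\[
Z\ge\mathcal H[g]=\frac{p}{\pi|w|^2}\Big(\int_\R g+O(|w|^{-1})\Big).
\]
So $Z\ge0$ for large $|w|$, contrary to Lemma \ref{l:unstable}.
\end{proof}

We can now complete the proof. First we show that $Z$ takes both signs arbitrarily far along $C$. Suppose, for instance, that $Z\ge0$ on $C$ for $p\ge p_0$. Since $Z$ is analytic on $C$ and $Z(O)\ne0$, there is a point of $C$ with $p>p_0$ at which $Z>0$. By Lemma \ref{l:both} it is the endpoint of a cross-cut on which $Z>0$. By the same lemma every negative nodal domain meets $C$, necessarily where $p<p_0$. So all negative nodal domains lie in the inner part of this cross-cut. Hence $Z\ge0$ for large $|w|$, which contradicts Lemma \ref{l:unstable}. The opposite sign is treated in the same way.

By \eqref{link} there are points $c_1,c_2,\dots$ of $C$, moving monotonically to infinity, at which $\beta_\alpha$ has alternating signs. The nodal domain $G_k$ of $\beta$ adjacent to $c_k$ meets $S$. Otherwise $|\beta|\mathbf 1_{G_k}$ would be a bounded subharmonic function in the quadrant with zero boundary values except possibly at $O$, and so it would vanish. We obtain cross-cuts $\gamma_k$ issuing from $c_k$. Consecutive ones are disjoint, so their endpoints $\phi_1<\phi_2<\cdots$ on $S$ are ordered in the same way as the points $c_k$. The values $\beta=\theta-\pi/6$ at these endpoints have alternating signs.

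For any $K$ and all large $j$ in the subsequence, $\theta_j-\pi/6$ also has alternating signs at $\phi_1,\dots,\phi_{K+2}$. Since $\tan\theta_j=|\eta_j'|$ on $S$, the function $|\eta_j'|-1/\sqrt3$ changes sign at least $K+1$ times on $(0,L_j)$. By the mean value theorem $\eta_j''$ changes sign at least $K$ times there. This proves Theorem \ref{thm:osc}. \qed

\begin{thebibliography}{99}

\bibitem{Amick} {\sc C.~J. Amick}, {\em Bounds for water waves}, Arch. Ration. Mech. Anal., 99 (1987), pp.~91--114.

\bibitem{AF} {\sc C.~J. Amick and L.~E. Fraenkel}, {\em On the behavior near the crest of waves of extreme form}, Trans. Amer. Math. Soc., 299 (1987), pp.~273--298.

\bibitem{AFT} {\sc C.~J. Amick, L.~E. Fraenkel, and J.~F. Toland}, {\em On the Stokes conjecture for the wave of extreme form}, Acta Math., 148 (1982), pp.~193--214.

\bibitem{AT} {\sc C.~J. Amick and J.~F. Toland}, {\em On solitary water-waves of finite amplitude}, Arch. Ration. Mech. Anal., 76 (1981), pp.~9--95.

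\bibitem{CG} {\sc G.~A. Chandler and I.~G. Graham}, {\em The computation of water waves modelled by Nekrasov's equation}, SIAM J. Numer. Anal., 30 (1993), pp.~1041--1065.

\bibitem{DHS} {\sc S.~A. Dyachenko, V.~M. Hur, and D.~A. Silantyev}, {\em Almost extreme waves}, J. Fluid Mech., 955 (2023); arXiv:2211.02875.

\bibitem{FL} {\sc R.~L. Frank and E.~Lenzmann}, {\em Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math., 210 (2013), pp.~261--318.

\bibitem{Survey} {\sc S.~V. Haziot, V.~M. Hur, W.~A. Strauss, J.~F. Toland, E.~Wahl\'en, S.~Walsh, and M.~H. Wheeler}, {\em Traveling water waves -- the ebb and flow of two centuries}, Quart. Appl. Math., 80 (2022), pp.~317--401.

\bibitem{KN} {\sc G.~Keady and J.~Norbury}, {\em On the existence theory for irrotational water waves}, Math. Proc. Cambridge Philos. Soc., 83 (1978), pp.~137--157.

\bibitem{Kobayashi} {\sc K.~Kobayashi}, {\em On the global uniqueness of Stokes' wave of extreme form}, IMA J. Appl. Math., 75 (2010), pp.~647--675.

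\bibitem{KL} {\sc V.~Kozlov and E.~Lokharu}, {\em Global bifurcation and highest waves on water of finite depth}, Arch. Ration. Mech. Anal., 247 (2023). Statement numbers refer to arXiv:2010.14156.

\bibitem{KL2} {\sc V.~Kozlov and E.~Lokharu}, {\em An asymptotic behaviour near the crest of waves of extreme form on water of finite depth}, arXiv:2103.14451.

\bibitem{Lewy} {\sc H.~Lewy}, {\em A note on harmonic functions and a hydrodynamical application}, Proc. Amer. Math. Soc., 3 (1952), pp.~111--113.

\bibitem{LHF} {\sc M.~S. Longuet-Higgins and M.~J.~H. Fox}, {\em Theory of the almost-highest wave: the inner solution}, J. Fluid Mech., 80 (1977), pp.~721--741.

\bibitem{McLeod84} {\sc J.~B. McLeod}, {\em The Froude number for solitary waves}, Proc. Roy. Soc. Edinburgh Sect. A, 97 (1984), pp.~193--197.

\bibitem{McLeod87} {\sc J.~B. McLeod}, {\em The asymptotic behavior near the crest of waves of extreme form}, Trans. Amer. Math. Soc., 299 (1987), pp.~299--302.

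\bibitem{McLeod97} {\sc J.~B. McLeod}, {\em The Stokes and Krasovskii conjectures for the wave of greatest height}, Stud. Appl. Math., 98 (1997), pp.~311--333.

\bibitem{Plotnikov82} {\sc P.~I. Plotnikov}, {\em Justification of the Stokes conjecture in the theory of surface waves}, Dinamika Sploshn. Sredy, 57 (1982), pp.~41--76.

\bibitem{Plotnikov91} {\sc P.~I. Plotnikov}, {\em Nonuniqueness of solutions of a problem on solitary waves, and bifurcations of critical points of smooth functionals}, Izv. Akad. Nauk SSSR Ser. Mat., 55 (1991), pp.~339--366.

\bibitem{PT} {\sc P.~I. Plotnikov and J.~F. Toland}, {\em Convexity of Stokes waves of extreme form}, Arch. Ration. Mech. Anal., 171 (2004), pp.~349--416.

\bibitem{Stokes} {\sc G.~G. Stokes}, {\em Considerations relative to the greatest height of oscillatory irrotational waves which can be propagated without change of form}, Mathematical and Physical Papers, 1 (1880), pp.~225--228.

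\bibitem{Toland} {\sc J.~F. Toland}, {\em On the existence of a wave of greatest height and Stokes's conjecture}, Proc. Roy. Soc. London Ser. A, 363 (1978), pp.~469--485.

\bibitem{Varvaruca06} {\sc E.~Varvaruca}, {\em Singularities of Bernoulli free boundaries}, Comm. Partial Differential Equations, 31 (2006), pp.~1451--1477.

\bibitem{VW} {\sc E.~Varvaruca and G.~S. Weiss}, {\em A geometric approach to generalized Stokes conjectures}, Acta Math., 206 (2011), pp.~363--403.

\end{thebibliography}
\end{document}
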